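\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\omC}{\widehat{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pa}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Wandering Julia components of complex type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A wandering Julia component of a rational map cannot keep three or more complementary components along its whole orbit unless at least four critical values lie in full wandering Julia components. The number four is optimal: in every degree $d\ge16$ we construct a rational map with exactly four such critical values and with a wandering Julia component all of whose iterates have infinitely many complementary components.
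\end{abstract}
\maketitle

\section{Introduction}
Throughout the paper, $f:\omC\to\omC$ is a rational map of degree at least two. We write $F_f$ for its Fatou set, $J_f$ for its Julia set and $V_f$ for its set of critical values; see \cite{Be,Mi} for background. The components of $F_f$ and $J_f$ are called Fatou domains and Julia components. A component is {\bf wandering} if its forward images are pairwise distinct. A continuum is {\bf full} if it does not separate the sphere.

By Sullivan's theorem no Fatou domain wanders \cite{Su}. By a theorem of McMullen, the first return map on a periodic Julia component which is not a point is conjugate to a rational map acting on its Julia set \cite{Mc}. Wandering Julia components are less well understood. For polynomials they are points \cite{BH,KS,QY}, and Zeng has recently shown that, for any rational map, a wandering Julia component which meets the boundary of a Fatou domain is a point \cite{Ze}. Wandering Jordan curves do occur \cite{Mc}, and for geometrically finite maps points and Jordan curves are the only possibilities \cite{PT}.

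We say that a wandering Julia component $K$ is of {\bf complex type} if $\omC\sm f^n(K)$ has at least three components for every $n\ge0$. Whether such a component can exist is a basic problem of the subject; see \cite[\S1]{GXY}. Cui, Peng and Tan excluded it when at most one full wandering Julia component contains critical values \cite{CPT}. Cui, Peng and Yang excluded it when no full wandering Julia component contains two critical values, and deduced that it does not occur for cubic rational maps \cite{CPY}. We extend the theorem on cubic maps as follows. Critical values are always counted without multiplicity.

\begin{thm}\label{thm:pos}
Suppose that at most three critical values of $f$ lie in full wandering Julia components. Then $f$ has no wandering Julia component of complex type. In particular, this holds in every degree for maps with at most five critical values.
\end{thm}

Our main result is that wandering components of complex type exist, and that they appear as soon as the count in Theorem \ref{thm:pos} allows.

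\begin{thm}\label{thm:main}
For every $d\ge16$ there is a rational map $f$ of degree $d$ with a wandering Julia component $K$ such that $\omC\sm f^n(K)$ has infinitely many components for every $n\ge0$. Exactly four critical values of $f$ lie in wandering Julia components. Moreover, $f$ has a full wandering Julia component which is not a point.
\end{thm}

The last assertion shows that the theorems of \cite{KS,QY,Ze} do not extend to all full wandering components of rational maps. We do not claim that $16$ is the least possible degree; the degrees $4\le d\le15$ are not decided here.

Theorem \ref{thm:pos} is proved in \S2 by refining the combinatorial method of \cite{CPT,CPY}. The plan for Theorem \ref{thm:main} comes from the wandering branch points of Blokh and Oversteegen \cite{BO}, as constructed by Buff, Canela and Roesch \cite{BCR}: a branch point is mapped to a critical point, and successive small perturbations postpone this event for ever. In our setting each of their two critical points is replaced by a Julia component carrying two critical points. The new difficulty is that two critical values, a definite distance apart, must be moved into one thin disc by an arbitrarily small perturbation. In \S3 we obtain such discs from a quadratic polynomial with spiralling external rays, of the kind introduced by Douady and Hubbard and studied by S\o rensen \cite{MiL,So}. The perturbations are carried out in \S4.

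\section{Critical values in full wandering components}
This section is devoted to the following statement, which contains both of the criteria from \cite{CPT,CPY} quoted above.

\begin{thm}\label{thm:four}
Suppose that $f$ has a wandering Julia component of complex type. Then some full wandering Julia component $E$ contains at least two critical values, and at least two more critical values lie in full wandering Julia components other than $E$.
\end{thm}

A {\bf hole} of a continuum is a component of its complement in $\omC$; it is simply connected. A continuum {\bf splits} three points if they lie in three different holes. Two disjoint continua cannot split the same three points. Indeed, if the first lies in the hole $H$ of the second, then the connected set $\omC\sm H$ misses the first and contains two of the points.

Let $L$ be a Julia component and $L'=f(L)$. The set $f^{-1}(L')$ consists of finitely many Julia components, each mapped onto $L'$ \cite[\S5.7]{Be}. For a hole $H$ of $L$, exactly one component $H^\circ$ of $H\sm f^{-1}(L')$ has boundary points in $L$. It is mapped properly onto a hole of $L'$, which we denote by $f_*H$. Since $f$ is open, every hole of $L'$ is of this form.

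\begin{lem}\label{lem:holes}
\begin{itemize}
\item[(1)] If $f(H)\ne\omC$, or if $f_*H$ contains at most one critical value, then $f$ maps $H$ properly onto $f_*H$.
\item[(2)] If $V_f$ lies in the union of two distinct holes of $L'$, then each of these two holes has exactly one preimage under $f_*$.
\item[(3)] If $L$ is wandering, then every hole of $L$ meets $J_f$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Suppose that $H^\circ\ne H$. Then $H^\circ$ is multiply connected, so $f_*H$ contains at least two critical values. Moreover $H$ contains a component $L_1$ of $f^{-1}(L')$. Every hole of $L'$ is the image of a component of $\omC\sm f^{-1}(L')$ adjacent to $L_1$, and these components lie in $H$. Hence $f(H)=\omC$.

(2) Remove a closed Jordan disc from each of the two holes, so as to leave an annulus $B\supset L'$ without critical values. The component $\wt B$ of $f^{-1}(B)$ containing $L$ is an annulus covering $B$. If $H'$ is one of the two holes, then $H'\cap B$ is an essential subannulus of $B$, so its preimage in $\wt B$ is connected. This preimage misses $L$ and meets every hole $H$ with $f_*H=H'$.

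(3) Otherwise the hole is a Fatou domain whose $n$-th image has its boundary in $f^n(L)$. This contradicts Sullivan's theorem.
\end{proof}

Let $K$ be a wandering Julia component of complex type, and put $K_n=f^n(K)$. Choose a fixed point $x_0\in J_f$ \cite[Corollary 12.7]{Mi}. It lies in no $K_n$. Let $\wh K_n$ be the complement of the hole of $K_n$ containing $x_0$. If $H\subset\wh K_n$ and $H'\subset\wh K_{n'}$ are holes of $K_n$ and $K_{n'}$, with $n\ne n'$ and $H\cap H'\neq\emptyset$, then
\begin{equation}\label{eq:nest}
\wh K_{n'}\subset H\quad\text{or}\quad\wh K_n\subset H'.
\end{equation}
Indeed, the first inclusion holds if $K_{n'}\subset H$. Otherwise the connected set $H\cup K_n$ misses $K_{n'}$, so $K_n\subset H'$ and the second holds.

Given a finite set $X$ with $f^{-1}(x_0)\subset X$ and $f(X)\subset X$, we call a hole of $K_n$ {\bf large} if it meets $X$, and {\bf small} otherwise.

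\begin{lem}\label{lem:X}
The set $X$ can be chosen so that the critical values in any small hole all belong to a single full wandering Julia component.
\end{lem}

\begin{proof}
Start with $X=f^{-1}(x_0)$. For $v\in V_f$, let $\mc H(v)$ be the family of holes of the sets $K_n$ which contain $v$ but not $x_0$. It is totally ordered by \eqref{eq:nest}. Let $E$ be its intersection, with $E=\omC$ if the family is empty. If $E$ contains a point with finite orbit, add this orbit to $X$. Then no small hole contains $v$.

Suppose that $E$ contains no such point. By Lemma \ref{lem:holes}(3) each member of $\mc H(v)$ contains periodic points, so there is no smallest member. By \eqref{eq:nest}, $E$ is a nested intersection of sets $\wh K_n$. Hence it is a full continuum, and $\pa E$ is a connected subset of $J_f$. The interior of $E$ contains no periodic point, so it lies in $F_f$. A Julia component meeting $E$ lies in every member of $\mc H(v)$. Thus $\pa E$ is a Julia component. By McMullen's theorem an eventually periodic component contains a point with finite orbit, so $\pa E$ is wandering. Now $E=\pa E$ by Lemma \ref{lem:holes}(3).

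Choose $H\in\mc H(v)$ with $H\cap V_f=E\cap V_f$, and add to $X$ a periodic orbit meeting $H$. Then every small hole containing $v$ lies in $H$. Doing this for each $v\in V_f$ proves the lemma.
\end{proof}

Fix such a set $X$. Each triple of points is split by at most one $K_n$. After replacing $K$ by an iterate, we may therefore assume that every $K_n$ misses $X\cup V_f$ and has at most two holes meeting $X\cup V_f$. In particular every $K_n$ has a small hole.

We call $n$ {\bf quiet} if $K_n$ has only one large hole, and {\bf critical} if a small hole of $K_n$ contains a critical value. A critical time is quiet, and the small hole in question is unique; we denote it by $H_n$. Lemma \ref{lem:holes} gives the following rules.
\begin{itemize}
\item[(a)] A small hole is mapped properly onto a hole not containing $x_0$.
\item[(b)] If $H$ is large and $f_*H$ is small, then $f_*H$ contains at least two critical values.
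\item[(c)] For $n\ge1$, a hole of $K_n$ meeting $X\cup V_f$ has exactly one preimage under $f_*$. If $n$ is quiet and not critical, this is true of every hole of $K_n$.
\end{itemize}

For a small hole $H$, let $\tau(H)$ be the least $k\ge1$ such that $f^k(H)$ meets $X$. It is finite, because $H$ meets $J_f$ and the iterated preimages of $x_0$ are dense in $J_f$. For quiet $n$, let $\rho(n)$ be the minimum of $\tau$ over the small holes of $K_n$. By (a) and the surjectivity of $f_*$, the first time after $n$ which is not quiet is $n+\rho(n)$. For critical $n$, put $\ell(n)=\tau(H_n)\ge\rho(n)$. We call a critical time $n$ {\bf turning} if $\ell(n)>\rho(n)$.

If $\wh K_{n'}\subset H_n$, then $\rho(n')\ge\ell(n)$. So by \eqref{eq:nest}, for distinct critical times $n,n'$ with $H_n\cap H_{n'}\ne\emptyset$,
\begin{equation}\label{eq:compare}
\rho(n')<\ell(n)\quad\Longrightarrow\quad\ell(n')\le\rho(n).
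\end{equation}

\begin{lem}\label{lem:turn}
Suppose that $s$ is not quiet. Let $H$ be a small hole of $K_s$, and put $r=s+\tau(H)$. Then there are critical times $b,t$ with $s<b\le t<r$ such that $H_b$ contains at least two critical values, $t$ is turning, and $b+\rho(b)=t+\rho(t)=r$.
\end{lem}

\begin{proof}
The hole $Z=f^{r-s}(H)$ is large and does not contain $x_0$, so $r$ is not quiet. If $r-1$ were not quiet, then by (b) and (c) its two large holes would be the only preimages of the two large holes of $K_r$. But $Z$ has a small preimage. So $r-1$ is quiet.

Let $b>s$ be the least integer such that all times in $[b,r)$ are quiet. By (c), one of the two large holes of $K_{b-1}$ is sent to a small hole. By (b) and (c), $b$ is critical, $H_b$ contains at least two critical values, and the only preimage of $H_b$ is large. In particular $H_b\ne f^{b-s}(H)$.

Suppose that no time in $[b,r)$ is turning. Then $f^{r-n}(H_n)=Z$ for every critical $n\in[b,r)$. We show by descending induction that for $b\le n\le r$ only one hole $Z_n$ of $K_n$ is sent to $Z$ by $f_*^{r-n}$. Assume this for some $n>b$. Either $n=r$, or $n$ is critical and $Z_n=H_n$, or $n$ is quiet and not critical. In each case $Z_n$ has only one preimage by (c), which completes the induction. For $n=b$ we get $H_b=f^{b-s}(H)$, a contradiction.
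\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Not all times are quiet. By Lemmas \ref{lem:turn} and \ref{lem:X}, there are a turning time $t_1$ and a full wandering Julia component $E$ with at least two critical values. Suppose that the other full wandering components contain at most one critical value $u$ in total. By Lemma \ref{lem:X}, each critical time $n$ is either of type $E$, meaning $E\subset H_n$, or of type $u$, meaning $H_n\cap V_f=\{u\}$. Note that \eqref{eq:compare} applies to any two times of the same type.

Given a turning time $t_i$, the time $s=t_i+\rho(t_i)$ is not quiet and $f^{\rho(t_i)}(H_{t_i})$ is a small hole of $K_s$. Lemma \ref{lem:turn} gives a time $b_{i+1}>t_i$ of type $E$ and a turning time $t_{i+1}\ge b_{i+1}$ with
\begin{equation}\label{eq:chain}
\rho(t_{i+1})\le\rho(b_{i+1})<\ell(t_i).
\end{equation}
If $t_i$ is of type $E$, then $\ell(b_{i+1})\le\rho(t_i)$ by \eqref{eq:compare}, and so $\rho(t_{i+1})\le\rho(t_i)$.

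Suppose that $t_i<t_j$ are of type $u$ and that all terms between them are of type $E$. Then $\rho(t_j)\le\rho(t_{i+1})<\ell(t_i)$, and \eqref{eq:compare} gives $\ell(t_j)\le\rho(t_i)<\ell(t_i)$. Thus $\ell$ decreases strictly along the terms of type $u$, and there are only finitely many of them. For all large $i$, both $t_i$ and $t_{i+1}$ are then of type $E$, and \eqref{eq:chain} and \eqref{eq:compare} give $\ell(t_{i+1})\le\rho(t_i)<\ell(t_i)$. This is impossible for positive integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
The first assertion follows from Theorem \ref{thm:four}. If $J_f$ is disconnected, then at least two critical values lie in $F_f$ or in periodic Julia components \cite[Theorem 3.1]{CPY}. This gives the second assertion.
\end{proof}

\noindent{\bf Remark}. The comparison of nested components by means of return times is taken from \cite{CPT} and \cite[Lemma 2.4]{CPY}. The additional ingredients are the forward invariant set $X$ and Lemma \ref{lem:turn}.

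\section{Spiralling external rays}
Let $p_c(z)=z^2+c$, and let $\mc K_c$ be its filled Julia set. The aim of this section is the following result.

\begin{thm}\label{thm:spiral}
There are a parameter $c$ with $\mc K_c$ connected and a rational map $R$ of degree $10$ with the following properties.
\begin{itemize}
\item[(1)] The poles of $R$ are $0$, $\infty$ and a point $\zeta_0$, of orders $4$, $5$ and $1$, and $R(\zeta)=\zeta^5+O(\zeta^4)$ at $\infty$.
\item[(2)] All finite critical values of $R$ lie in $\mc K_c$.
\item[(3)] Let $h$ be the branch of $R^{-1}$ on $\omC\sm\mc K_c$ with $h(\infty)=\zeta_0$. Then $\log|h|$ is bounded and a continuous branch of $\arg h$ is unbounded.
\end{itemize}
\end{thm}

When $\mc K_c$ is connected, let $\gamma_{c,\theta}(s)$, $s>0$, be the external ray of angle $\theta\in(0,1)$, parametrized by its potential. It depends continuously on $c$. If the ray lands at a point other than $c$, let
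$$
A_c(\theta)=\lim_{s\to0}\arg(\gamma_{c,\theta}(s)-c),
$$
where the argument is continuous in $s$ and tends to $2\pi\theta$ as $s\to\infty$.

A {\bf root} will mean a parameter $c_*$ with a cycle of some period $n$ and multiplier $e^{2\pi i/q}$, where $q\ge3$. We then write $G=p_c^{nq}$. For $c=c_*$ the sequence $G^k(c_*)$ converges to a point $a_*\ne c_*$ of the cycle, the {\bf root point}. We use the following standard facts \cite{DH,MiP}.
\begin{itemize}
\item The root point has exactly $q$ attracting directions, and every ray landing there is fixed by $G$. Two of these rays, of angles $0<\theta^-<\theta^+<1$, bound a sector containing $c_*$ and the rays of intermediate angles. Consequently
\begin{equation}\label{eq:jump}
A_{c_*}(\theta^-)=A_{c_*}(\theta^+)-2\pi .
\end{equation}
\item The multiplier of the attracting cycle maps a hyperbolic component conformally onto $\D$, and extends to a homeomorphism of the closures. Within the component, the Julia set and the closures of the periodic rays move holomorphically. The Fatou domain $U$ containing $c$ is a periodic Jordan domain, and its first return map has degree two. We write $\alpha$ for the attracting periodic point in $U$.
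\end{itemize}

The point $a_*$ persists as a point of period $n$ whose multiplier is a non-constant holomorphic function of $c$. A {\bf radial path} to $c_*$ is a path $c(r)\to c_*$, with $r\to1$ from one side, along which this point $z(r)$ has multiplier $re^{2\pi i/q}$. There are such paths on both sides. For $r<1$ the point $z(r)$ is attracting. For $r>1$ the other $q$ fixed points of $G$ near $a_*$ belong to a cycle of period $nq$, with some multiplier $\mu$. The sum $1/(1-r^q)+q/(1-\mu)$ of the fixed point indices stays bounded, so $1-\mu\sim q(r^q-1)$. Hence this cycle is attracting, and
\begin{equation}\label{eq:radial}
\mu\to1,\qquad\Arg(1-\mu)\to0\qquad\text{as }r\searrow1 ,
\end{equation}
where $\Arg$ is the principal argument. Thus $U$ and $\alpha$ are defined on either side, and $G(U)=U$.

\begin{lem}\label{lem:radial}
Suppose that $\gamma_{c_*,\theta}$ lands at $a_*$. Along a radial path, $\gamma_{c(r),\theta}$ lands at a point $x\in\pa U$ when $r$ is close to $1$. As $r\to1$, we have $A_{c(r)}(\theta)\to A_{c_*}(\theta)$, and the hyperbolic geodesic of $U$ from $x$ to $\alpha$ shrinks to the point $a_*$.
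\end{lem}

\begin{proof}
Take a local coordinate $y$, centred at the point of period $n$ and holomorphic in $c$, in which $p_c^n$ is linear up to $O(y^{q+1})$. Along the path, $G(y)=r^qy(1+b(c)y^q+O(y^{q+1}))$ with $b(c_*)\ne0$. In the variable $w=-1/(qb(c)y^q)$ this becomes
$$
w\mapsto r^{-q^2}(w+1+O(y)).
$$
Fix a large $\kappa$. Each of the regions $\{\re w+|\im w|>\kappa\}$ and $\{-\re w+|\im w|>\kappa\}$ corresponds to $q$ domains with $z(r)$ on their boundaries. We call them attracting and repelling petals, respectively. They lie in any prescribed neighbourhood of $a_*$ if $\kappa$ is large and $r$ is close to $1$. Because the factor $r^{-q^2}$ is real, for $r$ close to $1$ the map $G$ sends each attracting petal into itself, and its local inverse $G^{-1}$ sends each repelling petal into itself.

At $c_*$, a fundamental segment of the ray lies in a repelling petal, and some iterate $G^k(c_*)$ lies in an attracting petal. Both facts persist for $r$ close to $1$. Then the whole tail of the ray, from a fixed potential on, lies in the repelling petal. Since $\kappa$ is arbitrary, $A_{c(r)}(\theta)\to A_{c_*}(\theta)$. The landing point $x$ is a repelling fixed point of $G$ in the closure of this petal, so $G^{-k}\to x$ on the petal by Vitali's theorem. The attracting petals lie in the Fatou set by Montel's theorem, and one of them lies in $U$.

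If $r<1$, then $z(r)$ is in the Fatou set, so all attracting petals lie in $U$. If $r>1$, then $G^{-k}\to z(r)$ on all repelling petals, so $x=z(r)$. In both cases we can choose an attracting petal $P^+\subset U$ and a repelling petal $P^-$ on which $G^{-k}\to x$, having in common a point with $w=2i\kappa$. Join this point to its image by an arc in $P^+\cap P^-$. The forward and backward images of the arc form a curve from $x$ to $\alpha$. It lies in $P^+\cup P^-$ and in the Fatou set, hence in $U$. So $x\in\pa U$.

By the Gehring--Hayman theorem \cite[Theorem 4.20]{Po}, the diameter of a geodesic of $U$ is at most an absolute constant times the diameter of any curve in $U$ with the same endpoints. This proves the last assertion.
\end{proof}

\begin{lem}\label{lem:shift}
Suppose that $\gamma_{c_*,\theta}$ lands at the root point $a_*$. Then there is a root $c'\ne c_*$, with root point $a'$ and with a ray $\gamma_{c',\theta'}$ landing at $a'$, such that $(c',a')$ is arbitrarily close to $(c_*,a_*)$ and
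$$
A_{c'}(\theta')<A_{c_*}(\theta)-\pi .
$$
\end{lem}

\begin{proof}
Consider the hyperbolic component of period $nq$ which contains a radial path to $c_*$ with $r>1$. Parametrize its closure by the multiplier $\mu\in\ol\D$, and write $c_\mu$, $U_\mu$, $\alpha_\mu$. The function $\alpha_\mu$ extends continuously to $\ol\D$, since its cluster set at a boundary point is connected and finite. By \eqref{eq:radial} and Lemma \ref{lem:radial}, $(c_\mu,\alpha_\mu)=(c_*,a_*)$ at $\mu=1$.

For $\mu\in\D$ there is a unique Riemann map $\psi_\mu:\ol\D\to\ol U_\mu$ which conjugates
$$
B_\mu(\zeta)=\zeta\,\frac{\zeta+\mu}{1+\bar\mu\zeta}
$$
to $G$. It is jointly continuous in $(\mu,\zeta)$, because the Jordan curve $\pa U_\mu$ moves continuously. The only fixed point of $B_\mu$ on the unit circle is $(1-\mu)/(1-\bar\mu)$, and its critical value in $\D$ is
$$
v_\mu=\psi_\mu^{-1}(c_\mu)=-\mu^2\big/\big(1+\sqrt{1-|\mu|^2}\,\big)^2 .
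$$
Let $\eta(\mu,\zeta)$ be a continuous argument of $(\psi_\mu(\zeta)-c_\mu)/(\zeta-v_\mu)$ on $\D\times\ol\D$. If a periodic ray of angle $\varphi\in(0,1)$ lands on $\pa U_\mu$ for one $\mu$, then it does so for all $\mu\in\D$. There is then a unique real number $t=t_\varphi(\mu)$ such that the landing point is $\psi_\mu(e^{it})$ and
$$
A_{c_\mu}(\varphi)=\eta(\mu,e^{it})+t+\Arg(1-v_\mu e^{-it}).
$$
It is continuous in $\mu$. The ray of angle $\theta$ lands at the fixed point of $G$ on $\pa U_\mu$. After adding a multiple of $2\pi$ to $\eta$, we have
\begin{equation}\label{eq:t}
t_\theta(\mu)=2\Arg(1-\mu),\qquad t_\varphi(\mu)\le t_\theta(\mu)+2\pi .
\end{equation}
To see the inequality, lift the rays by $\log(z-c_\mu)$ to the universal cover of $\C\sm U_\mu$. The lifts asymptotic to the heights $2\pi\varphi<2\pi(\theta+1)$ are disjoint, and they land at the boundary points with parameters $t_\varphi$ and $t_\theta+2\pi$.

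For $\re\mu>0$, the function $L(\mu)=\eta(\mu,0)+2\Arg\mu$ is a continuous argument of $\alpha_\mu-c_\mu$. Since $a_*\ne c_*$, it extends continuously to a neighbourhood of $1$ in $\ol\D$. Continue $\arg(z-c_\mu)$ along the ray of angle $\varphi$, and then along the geodesic to $\alpha_\mu$, assuming that this geodesic misses $c_\mu$. Along the radius from $e^{it}$ to $0$, the argument of $\zeta-v_\mu$ stays in $(t-\pi,t+\pi)$. So the value reached at $\alpha_\mu$ is
\begin{equation}\label{eq:j}
L(\mu)+2\pi j,\quad\text{where $j\in\mathbb Z$ and }\ |2\Arg\mu+2\pi j-t_\varphi(\mu)|<\pi .
\end{equation}

First take $\varphi=\theta$, and let $\mu\to1$ along the radial path. By \eqref{eq:radial} and \eqref{eq:t} we have $j=0$. Lemma \ref{lem:radial} gives $A_{c_*}(\theta)=L(1)$.

Next let $\vartheta=2\pi/q'$ with $q'$ a large integer, and let $c'$ be the parameter with $\mu=e^{i\vartheta}$. It is a root, and $\mu=re^{i\vartheta}$, $r<1$, is a radial path to it. By Lemma \ref{lem:radial} its root point is $a'=\alpha_{e^{i\vartheta}}$. So $(c',a')\to(c_*,a_*)$ as $q'\to\infty$. Let $\varphi$ be the angle of any ray landing at $a'$. As $r\to1$, \eqref{eq:t} gives $t_\varphi\le\pi+\vartheta+o(1)$, and then \eqref{eq:j} gives $2\pi j<2\pi-\vartheta+o(1)$. Thus $j\le0$, and $A_{c'}(\varphi)\le L(e^{i\vartheta})$ by Lemma \ref{lem:radial}. By \eqref{eq:jump} applied to $c'$, one of these angles $\theta'$ satisfies $A_{c'}(\theta')\le L(e^{i\vartheta})-2\pi$. Since $L(e^{i\vartheta})\to L(1)$, the lemma follows.
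\end{proof}

For $a\ne b$ in $\C$, let
$$
Q_{a,b}(\zeta)=\frac{a+b}2+\frac{a-b}4\Big(\zeta+\frac1\zeta\Big).
$$
This map has degree two, poles $0,\infty$, and critical values $a,b$.

\begin{lem}\label{lem:lift}
Let $\gamma$ be an external ray landing at $a$ and missing $b$. The change of $\arg\zeta$ along its lift under $Q_{a,b}$ starting at $\infty$ equals the change of $\arg(z-b)$ along $\gamma$.
\end{lem}

\begin{proof}
Put $z=Q_{a,b}(\zeta)$ and $\omega=(\zeta-1)/(\zeta+1)$. Then $\omega^2=(z-a)/(z-b)$ and $z-b=(a-b)\zeta/(1+\omega)^2$. The closed ray gives a path $\omega(t)$, $0\le t\le1$, from $0$ to $1$, with $\omega(t)^2$ injective. We must show that $\arg(1+\omega)$ has total change zero along it. For small $\delta$, replace the part of the path before the last time with $|\omega|=\delta$ by a straight segment. This preserves the total change and the injectivity of $\omega^2$. The paths $t\mapsto\omega(rt)/\omega(r)$, $0<r\le1$, join $0$ to $1$ and miss $-1$. For small $r$ they are straight.
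\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spiral}]
Choose a root $c_1$ on the boundary of the hyperbolic component of period three attached to the main cardioid at the multiplier $e^{2\pi i/3}$, other than the point of attachment. For $c$ near $c_1$, the rays of angles $1/7$ and $2/7$ land at a repelling fixed point and bound an open sector $\Sigma_c\ni c$, whose boundary moves continuously \cite{MiP}. The root point $a_1$ lies in $\Sigma_{c_1}$, because it is a parabolic point on the boundary of the Fatou domain containing $c_1$.

Repeated use of Lemma \ref{lem:shift} gives roots $c_k$, root points $a_k$ and angles $\theta_k$ with $A_{c_k}(\theta_k)\to-\infty$. By Lemma \ref{lem:lift}, at step $k$ we can choose $s_k\in(0,1)$ such that $\arg\zeta$ changes by at least $|A_{c_k}(\theta_k)|-C$, in absolute value, along either lift of $\gamma_{c_k,\theta_k}([s_k,1])$ under $Q_{a_k,c_k}$. Here $C$ is independent of $k$, since the part of the ray with potential at least $1$ contributes a bounded amount. The change along this compact piece is continuous in the pair $(c,a)$. By making each step small enough in terms of the previous ones, we obtain a limit $(c_k,a_k)\to(c,a)$ such that:
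\begin{itemize}
\item $a$ and $c$ are distinct points of $\mc K_c\cap\Sigma_c$, and $\mc K_c$ is connected;
\item $a_k\in\Sigma_{c_k}$, and hence $1/7<\theta_k<2/7$, for all $k$;
\item the change of $\arg\zeta$ along the lifts of $\gamma_k=\gamma_{c,\theta_k}([s_k,1])$ under $Q_{a,c}$ is unbounded as $k\to\infty$.
\end{itemize}

Let $S$ be the closed Jordan disc formed by the points of $\ol\Sigma_c$ of potential at most $1$. It contains every $\gamma_k$. The landing points $\pm\beta$ of the rays of angles $0$ and $1/2$ lie outside $\ol\Sigma_c$. The critical values of
$$
R_1(\zeta)=\beta+\zeta^{-4},\qquad R_2(\zeta)=\beta-2\beta\,\frac{5^5}{6^6}\,\frac{\zeta^6}{\zeta-1}
$$
belong to $\{\beta,-\beta,\infty\}$. Let $S_1$ be any component of $R_1^{-1}(S)$. Let $S_2$ be the image of $S$ under the branch of $R_2^{-1}$ on $\ol\Sigma_c\cup\{\infty\}$ which sends $\infty$ to the simple pole $1$. Join $a$ to $c$ by an arc in the interior of $S$. Slit the two spheres along its lifts in $S_1$ and $S_2$, and glue them crosswise. The result is a sphere on which $R_1$ and $R_2$ define a rational map $R$ of degree $10$, with finite critical values $\pm\beta,a,c$. In a suitable coordinate (1) and (2) hold.

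By (2), $R^{-1}(\omC\sm\mc K_c)$ has three components, one for each pole. So $h$ is well defined and univalent, and its image omits neighbourhoods of $0$ and $\infty$. The discs $S_1$ and $S_2$ have merged into a closed annulus $\wt S$, which is a component of $R^{-1}(S)$ and separates $0$ from $\infty$. By the choice of $S_2$ we have $h(\gamma_k)\subset\wt S$. Both $R:\wt S\to S$ and $Q_{a,c}:Q_{a,c}^{-1}(S)\to S$ are double covers branched over $a$ and $c$. Hence there is a homeomorphism $\iota:Q_{a,c}^{-1}(S)\to\wt S$ with $R\circ\iota=Q_{a,c}$. Both annuli are compact and essential in $\C\sm\{0\}$, so one of the functions $\arg\iota(\zeta)\pm\arg\zeta$ is single-valued and bounded. Therefore the change of $\arg h$ along $\gamma_k$ is unbounded.
\end{proof}

\noindent{\bf Remark}. Iterated satellite bifurcation is the construction of Douady and Hubbard described in \cite{MiL}, and S\o rensen \cite{So} pointed out the resemblance of such Julia sets to a topologist's spiral. We have included a proof because we need the precise winding statement above.

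\section{Perturbations of critical components}
Fix $d\ge16$, and take $c$, $R$, $h$ from Theorem \ref{thm:spiral}. We first work with a family of partially defined maps, and pass to a rational map at the end.

Let $\T$ be the unit circle and $V=\{|z|<2\}$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small fixed $\ve>0$ and for $\lambda=(v_1,v_2,w_1,w_2)\in\C^4$ near $\lambda_0=(1,-1,1,-1)$, define
\begin{align*}
g_0(z)&=\ve^{100}p_c(z/\ve^{100}),\\
g_1(z)&=z^5+\chi(|z|/\ve^{49/5})\big(\ve^{100}R(z/\ve^{20})-z^5\big),\\
g_2(z)&=Q_{v_1,v_2}(z/\ve^{48}),\qquad g_3(z)=Q_{w_1,w_2}(z/\ve^{47}),\\
g_i(z)&=z/\ve^{46}-5i\qquad(4\le i\le d-13).
\end{align*}
Their degrees add up to $2+10+2+2+(d-16)=d$. The map $g_1$ is holomorphic outside $N=\{\ve^{49/5}\le|z|\le2\ve^{49/5}\}$. On $N$ it is, after rescaling, $C^1$-close to $z^5$. So it is quasiregular, it has no branch point in $N$, and $|g_1|$ is comparable to $\ve^{49}$ there. The finite critical values of $g_0$ and $g_1$ lie in $\ve^{100}\mc K_c$.

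Put $U_i=g_i^{-1}(V)$. Then $U_0\subset\{|z|<2\ve^{50}\}$. The sets $U_2$ and $U_3$ are annuli on whose closures $|z|$ is within a factor less than $5$ of $\ve^{48}$ and $\ve^{47}$, respectively. The $U_i$ with $i\ge4$ are discs on which $|z|$ is comparable to $\ve^{46}$. Finally $U_1\subset\{C^{-1}\ve^{45}<|z|<2^{1/5}\}$, with $C$ independent of $\ve$, because the pole of $R$ at $0$ has order four. Hence for small $\ve$ the sets $\ol U_i$ and $g_1(N)$ are pairwise disjoint and contained in $V$. The maps $g_i$ together form a proper branched covering
$$
g=g_\lambda:\ U=\bigcup_iU_i\longrightarrow V .
$$
Let $\mc N_\lambda$ be the compact set of points which can be iterated indefinitely. All other points are said to {\bf escape}; this is an open condition on $(\lambda,z)$. Near $\mc N_\lambda$ the map $g$ is holomorphic in $(\lambda,z)$. It sends components of $\mc N_\lambda$ onto components of $\mc N_\lambda$.

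The annulus $\A=\{\ve^{48}/5<|z|<2\}$ contains $\ol U_i$ for $i\ge1$, and
\begin{equation}\label{eq:power}
g^m(z)=z^{5^m}\quad\text{whenever }z^{5^m}\in\A .
\end{equation}
On each side of $\T$, the annulus $\A$ contains a circle centred at $0$ which misses $U$. By \eqref{eq:power}, escaping circles accumulate on $\T$ from both sides. So $\T$ is a component of $\mc N_\lambda$, and so is every component of $g^{-n}(\T)$.

A Jordan curve $S$ is {\bf regular} if $g^n(S)=\T$ for some $n\ge0$ and $g^n$ has no critical point on $S$. It is then a component of $g^{-n}(\T)$. For $l\ge0$, let $\Delta_l$ be the image of $\omC\sm g_0^{-l}(\ol\D)$ under $z\mapsto\ve^{20}h(z/\ve^{100})$. By Theorem \ref{thm:spiral}, these are Jordan domains such that
\begin{equation}\label{eq:long}
\ol\Delta_l\subset\Delta_{l+1}\subset\A,\quad\text{and the oscillation of $\arg z$ on $\Delta_l$ tends to $\infty$.}
\end{equation}
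Each $\pa\Delta_l$ is a regular curve. Its orbit involves only $g_0$ and $g_1$, which do not depend on $\lambda$.

If a Jordan curve $S\subset V$ passes through $v_1$ and $v_2$, then $g_2^{-1}(S)$ consists of four arcs joining the two critical points of $g_2$. It has four holes: one contains $0$, one contains $\infty$, and the other two are mapped conformally onto the inside of $S$. The same holds for $g_3$. At $\lambda_0$, choose three escaping points $x_1,x_2,x_3$ split by $g_2^{-1}(\T)$. From now on $\lambda$ stays in a neighbourhood of $\lambda_0$ on which these points escape.

\begin{thm}\label{thm:model}
There are a parameter $\lambda$ and a component $\xi$ of $\mc N_\lambda$ such that:
\begin{itemize}
\item[(1)] $\xi$ splits $x_1,x_2,x_3$;
\item[(2)] the sets $g^i(\xi)$, $i\ge0$, are pairwise disjoint and contain no critical point;
\item[(3)] for infinitely many $i$, the set $g^i(\xi)$ lies in $\{z:z^5\in\A\}$ and separates $0$ from $\infty$.
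\end{itemize}
\end{thm}

We call a parameter {\bf admissible of order $k$} if the following conditions hold.
\begin{itemize}
\item[(i)] The points $v_1,v_2$ lie on a regular curve $S$, and $w_1,w_2$ lie on a regular curve $S'$.
\item[(ii)] For some, hence every, $n$ with $g^n(S)=g^n(S')=\T$, the map
$$
\lambda\mapsto\big(g_\lambda^n(v_1),g_\lambda^n(v_2),g_\lambda^n(w_1),g_\lambda^n(w_2)\big)
$$
has invertible derivative at this parameter.
\item[(iii)] There is a component $\xi$ of $\mc N_\lambda$ splitting $x_1,x_2,x_3$ such that $g^k$ has no critical point on $\xi$ and maps it onto $g_2^{-1}(S)$ or onto $g_3^{-1}(S')$.
\end{itemize}
The parameter $\lambda_0$ is admissible of order $0$.

Fix an admissible parameter $\lambda^*$, with $S,S',n,k,\xi$ as above. We assume that $g^k(\xi)=g_2^{-1}(S)$; in the other case one exchanges the roles of $g_2$ and $g_3$ throughout. Let $\mc T=\{e^{-\delta}<|\zeta|<e^\delta\}$ with $\delta$ small. Let $\nu,\nu'\in\mathbb Z\sm\{0\}$ be the degrees of the coverings $g^n:S\to\T$ and $g^n:S'\to\T$, all curves being oriented counterclockwise. Inverting roots of $g_\lambda^n$, we obtain univalent maps $\sigma_\lambda,\tau_\lambda$ from a neighbourhood of $\ol{\mc T}$ into $V$, holomorphic in $\lambda$ near $\lambda^*$, with
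$$
g^n\circ\sigma_\lambda(\zeta)=\zeta^\nu,\quad g^n\circ\tau_\lambda(\zeta)=\zeta^{\nu'},\quad\sigma_{\lambda^*}(\T)=S,\quad\tau_{\lambda^*}(\T)=S'.
$$
They send the inner boundary of $\mc T$ to the inner boundary of its image.

Put $W_\lambda=\sigma_\lambda(\mc T)$, and let $\wt W_\lambda$ be the component of $g_\lambda^{-k-1}(W_\lambda)$ containing the fixed set $\xi$. At $\lambda^*$ the components $\xi,\dots,g^k(\xi)$ are distinct, since only the last one contains critical points. As $\delta\to0$ and $\lambda\to\lambda^*$, the closure of $\wt W_\lambda$ shrinks to $\xi$. We fix $\delta$ so small that $\zeta^{5\nu}\in\A$ on $\mc T$ and that, for all $\lambda$ near $\lambda^*$:
\begin{itemize}
\item the closure of $\wt W_\lambda$ contains no $x_i$ and no critical point of $g^k$;
\item the sets $g^i(\wt W_\lambda)$, $0\le i\le k$, are pairwise disjoint, and the last is $g_2^{-1}(W_\lambda)$.
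\end{itemize}
Thus $G=g^{k+1}:\wt W_\lambda\to W_\lambda$ is a finite unbranched covering followed by a double covering branched over $v_1$ and $v_2$. In particular:
\begin{itemize}
\item[$(*)$] If $D\subset W_\lambda$ is a simply connected domain, then each component of $G^{-1}(D)$ is a disc or an annulus.
\end{itemize}
A disc or an annulus which misses $x_1,x_2,x_3$ contains no continuum splitting them, since two of the points lie in the same component of its complement.

\begin{lem}\label{lem:open}
Let $\lambda$ be close enough to $\lambda^*$, and let $\xi'$ be a component of $\mc N_\lambda$ splitting $x_1,x_2,x_3$. Then $\xi',\dots,g^k(\xi')$ are pairwise disjoint and $g^k$ has no critical point on $\xi'$. Moreover, $g^{k+1+n}(\xi')$ lies in $\{z:z^5\in\A\}$ and separates $0$ from $\infty$.
\end{lem}

\begin{proof}
The component $\xi$ has a neighbourhood $O$, relatively compact in $\wt W_{\lambda^*}$, whose boundary escapes. For $\lambda$ close to $\lambda^*$, the boundary still escapes and $O\subset\wt W_\lambda$. The continua $\xi$ and $\xi'$ split the same points, so they meet. Hence $\xi'\subset O$, which gives the first assertion. If $G(\xi')$ did not separate the two boundary curves of $W_\lambda$, it would miss an arc joining them, and so lie in a simply connected subdomain of $W_\lambda$. This is excluded by $(*)$. The second assertion follows on applying the covering $g^n|_{W_\lambda}$.
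\end{proof}

\begin{lem}\label{lem:step}
There are admissible parameters of order greater than $k$ arbitrarily close to $\lambda^*$.
\end{lem}

\begin{proof}
By (ii), the functions $s_i=\sigma_\lambda^{-1}(v_i)$ and $t_i=\tau_\lambda^{-1}(w_i)$, $i=1,2$, are local coordinates near $\lambda^*$. We write $\lambda=(s,t)$, so that $\lambda^*=(s^*,t^*)\in\T^2\times\T^2$. Fix small bidiscs $\Pi$ about $s^*$ and $\Pi'$ about $t^*$, such that $|t_1-t_2|$ is bounded below on $\Pi'$ and all the objects above are defined on the closure of $\Pi\times\Pi'$. We take a large integer $m$, and then an integer $l$ which is large in terms of $m$.

\vskip 0.24cm
\noindent{\bf Step 1. The choice of $w_1,w_2$}. Let $D_1\Subset D_2$ be the images of $\Delta_l\Subset\Delta_{l+1}$ under a branch of $z^{1/(\nu'5^m)}$. These Jordan domains lie within distance $O(5^{-m})$ of $\T$. By \eqref{eq:power}, $\tau_\lambda(\pa D_1)$ and $\tau_\lambda(\pa D_2)$ are regular curves. By \eqref{eq:long}, the oscillation $M$ of $\arg\zeta$ on $D_1$ is as large as we please if $l$ is large. In particular $D_1$ meets every half-line from the origin. Let $t_i\in\pa D_2$ be the point of $\ol D_2$ of least modulus on the half-line through $t_i^*$. We fix $t=(t_1,t_2)\in\Pi'$ and consider $\lambda=(s,t)$ with $s\in\Pi$.

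Let $Z$ be $\mc T$ with the two slits $\{rt_i:r\le1\}$ removed. Then $Z$ is an annulus containing $D_2$, and $w_1,w_2$ lie in the bounded component of $\C\sm\tau_\lambda(Z)$. Outside that component there is a branch $j$ of $Q_{w_1,w_2}^{-1}$ with $j(\infty)=\infty$. The function
$$
\phi(\zeta)=\log\big(j(\tau_\lambda(\zeta))/\zeta\big)
$$
is single-valued on $Z$. Since $|j'(z)/j(z)|=|z-w_1|^{-1/2}|z-w_2|^{-1/2}$, we have
$$
|\phi'(\zeta)|\le C\big(|\zeta-t_1|^{-1/2}+|\zeta-t_2|^{-1/2}\big),
$$
with $C$ independent of $m$, $l$ and $s$. Every point of $Z$ is joined to the outer circle by a radial segment in $Z$. Integrating along these segments and along the outer circle, we see that the oscillation of $\phi$ is bounded by a constant $C'$ independent of $m$, $l$ and $s$. So $\arg(j\circ\tau_\lambda)$ has oscillation at least $M-C'$ on $D_1$.

\vskip 0.24cm
\noindent{\bf Step 2. The choice of $v_1,v_2$}. The map $\ve^{47}j\circ\tau_\lambda$ sends $D_2$ into $U_3\subset\A$. On the simply connected set $\Pi\times D_2$, choose a holomorphic branch
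$$
u_s(y)=\big(\ve^{47}j(\tau_\lambda(y))\big)^{1/(\nu5^m)}.
$$
It is univalent in $y$, and $\log|u_s(y)|=O(5^{-m})$ uniformly in $l$, $s$ and $y$. By \eqref{eq:power},
\begin{equation}\label{eq:u}
g^{n+m+1}\circ\sigma_\lambda\circ u_s=\tau_\lambda\quad\text{on }D_2 .
\end{equation}
Choose $l$ so that $M-C'>2\pi|\nu|5^m$. The harmonic function $\arg u_{s^*}$ then has oscillation greater than $2\pi$ on $D_1$, and hence on the connected set $\pa D_1$. So there are $y_1,y_2\in\pa D_1$ with $u_{s^*}(y_i)/s_i^*>0$.

A branch of $\log(u_s(y_i)/s_i^*)$ is real at $s=s^*$, and its real part is $O(5^{-m})$ on $\Pi$. Hence $\Psi(s)=(u_s(y_1),u_s(y_2))$ converges to the constant $s^*$ locally uniformly on $\Pi$ as $m\to\infty$. For large $m$, it is a contraction of a small ball about $s^*$ and has a fixed point $s$, which tends to $s^*$. We claim that $\lambda=(s,t)$, which is arbitrarily close to $\lambda^*$, is admissible.

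The points $w_i$ lie on the regular curve $\tau_\lambda(\pa D_2)$. The points $v_i=\sigma_\lambda(u_s(y_i))$ lie on $\sigma_\lambda(u_s(\pa D_1))$, which is regular by \eqref{eq:u}. This is (i).

For parameters near $\lambda$ put $Y_i=\tau_\lambda^{-1}(g^{n+m+1}(v_i))$. High iterates of $v_i$ and $w_i$ are obtained from $Y_i$ and $t_i$ by locally univalent functions which do not depend on the parameter. So (ii) amounts to the invertibility of the matrix $\pa Y/\pa s$. For our fixed $t$ we have $u_s(Y_i)=s_i$ by \eqref{eq:u}. Differentiating gives
$$
\operatorname{diag}\big(u_s'(y_1),u_s'(y_2)\big)\,\frac{\pa Y}{\pa s}=I-\frac{\pa\Psi}{\pa s},
$$
and the right side is invertible. This is (ii).

\vskip 0.24cm
\noindent{\bf Step 3. The new splitting component}. Put
$$
\Gamma_0=g_3^{-1}(\tau_\lambda(\pa D_2)),\qquad\Gamma=\sigma_\lambda\big(\{\zeta:\zeta^{\nu5^m}\in\Gamma_0\}\big).
$$
By the description of the holes of $\Gamma_0$ given above, $\Gamma$ is a connected finite graph. The set $W_\lambda\sm\Gamma$ consists of finitely many discs and of two annuli, each lying between $\Gamma$ and one boundary curve of $W_\lambda$. One of the discs is $\sigma_\lambda(u_s(D_2))$, and it contains both critical values $v_1,v_2$ of $G$.

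Let $\wt\Gamma=G^{-1}(\Gamma)\subset\wt W_\lambda$. By $(*)$, the preimages of the discs are discs or annuli. The preimages of the two annuli are annuli, each lying between $\wt\Gamma$ and one boundary curve of $\wt W_\lambda$. Each of the latter, together with the adjacent component of $\omC\sm\wt W_\lambda$, forms a disc. Thus all components of $\omC\sm\wt\Gamma$ are discs or annuli. Since $\xi\subset\wt W_\lambda$, the points $x_1,x_2,x_3$ lie in different components of $\omC\sm\wt W_\lambda$, and hence in three different discs.

Consider the tree whose vertices are the components of $\wt\Gamma$ and of $\omC\sm\wt\Gamma$, with an edge for each adjacency. The three discs are distinct leaves. The vertex at which the paths between them meet has valence at least three, so it is neither a disc nor an annulus. It is therefore a component $\xi'$ of $\wt\Gamma$, and it splits $x_1,x_2,x_3$. The iterate $g^{k+1+n+m}$ maps $\xi'$ onto $\Gamma_0$, and has no critical point on it because $\Gamma$ misses $v_1$ and $v_2$. As a component of an iterated preimage of $\T$, the set $\xi'$ is a component of $\mc N_\lambda$. So (iii) holds with order $k+1+n+m$.
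\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Starting from $\lambda_0$, use Lemma \ref{lem:step} to choose admissible parameters $\lambda_j$ of strictly increasing orders $k_j$, and nested closed balls centred at $\lambda_j$, with radii tending to zero, on which Lemma \ref{lem:open} holds for $\lambda^*=\lambda_j$. Let $\lambda$ be the common point of the balls.

A subsequence of the components $\xi_j$ given by (iii) converges in the Hausdorff metric. Since escape is an open condition, the limit lies in a component $\xi$ of $\mc N_\lambda$. A path joining two of the points $x_i$ and missing $\xi$ would miss some $\xi_j$. So $\xi$ splits $x_1,x_2,x_3$. Lemma \ref{lem:open}, applied for every $j$, gives (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\lambda$ and $\xi$ from Theorem \ref{thm:model}. We extend $g$ to the sphere. On $\{|z|\ge2^{1/5}\}$ put $g(z)=z^5$. Every other component $P$ of $\omC\sm U$ is bounded by analytic curves on which $g$ covers $\pa V$, with degrees $d_1,\dots,d_r$, say. Let $\varphi(z)=\sum_{i=1}^r(z-i)^{-d_i}$. For large $M$ the set $P'=\{|\varphi|\le M\}$ is a sphere with $r$ discs removed, and $2M/\varphi$ maps it onto $\omC\sm V$ with the same boundary degrees. On $P$, define $g$ as the composition of $2M/\varphi$ with an orientation preserving diffeomorphism $P\to P'$, chosen to match the given boundary values.

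The extension is quasiregular, and it has degree $d$ because $g^{-1}(V)=U$. It is holomorphic outside $N$ and the sets $P$. It maps $N$ into one of the sets $P$, and each $P$ into the invariant disc $\omC\sm V$, where it equals $z^5$. So every orbit passes at most twice through the set where $g$ is not holomorphic. By the surgery principle \cite{Sh}, $g$ is quasiconformally conjugate to a rational map $f$ of degree $d$. We use the conjugacy to identify the two maps. Then $\omC\sm\mc N_\lambda$ is the basin of $\infty$, and $J_f=\pa\mc N_\lambda$.

The component $\xi$ is wandering, so its interior is empty by Sullivan's theorem. Hence $K=\xi$ is a wandering Julia component. Let $b_i\le\infty$ be the number of holes of $K_i=f^i(K)$. The sequence $(b_i)$ is non-increasing, because $f_*$ is surjective. If $b_i\le2$, then $K_i$ has arbitrarily small neighbourhoods which are discs or annuli. So does $K$, since $f^i$ has no critical point on it. This is impossible, as $K$ splits three points. Thus $b_i\ge3$ for all $i$.

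Let $i$ be as in Theorem \ref{thm:model}(3). A continuum separating $0$ from $\infty$ meets its image under every rotation about $0$. So $K_i$ is the whole preimage of $K_{i+1}$ under $z^5$. It follows that $0$ and $\infty$ lie in different holes of $K_{i+1}$, and that $b_i-2=5(b_{i+1}-2)$. This holds for infinitely many $i$, which forces $b_i=\infty$ for all $i$.

Every critical value other than $v_1,v_2,w_1,w_2$ lies in the basin of $\infty$ or in $\ve^{100}\mc K_c$. The interior of the latter set lies in $F_f$, and its boundary lies in a fixed Julia component. So at most four critical values lie in wandering Julia components. By Theorem \ref{thm:four} there are exactly four, and two of them lie in one full wandering Julia component, which is therefore not a point.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} A.~F. Beardon, \emph{Iteration of Rational Functions}, Springer, 1991.
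\bibitem{BO} A.~Blokh and L.~Oversteegen, Wandering triangles exist, \emph{C. R. Math. Acad. Sci. Paris} 339 (2004), 365--370.
\bibitem{BH} B.~Branner and J.~H. Hubbard, The iteration of cubic polynomials, Part II: patterns and parapatterns, \emph{Acta Math.} 169 (1992), 229--325.
\bibitem{BCR} X.~Buff, J.~Canela and P.~Roesch, Julia sets with a wandering branching point, arXiv:1801.09539.
\bibitem{CPT} G.~Cui, W.~Peng and L.~Tan, On the topology of wandering Julia components, \emph{Discrete Contin. Dyn. Syst.} 29 (2011), 929--952.
\bibitem{CPY} G.~Cui, W.~Peng and L.~Yang, Wandering Julia components of cubic rational maps, arXiv:2308.15125.
\bibitem{DH} A.~Douady and J.~H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}, Publ. Math. d'Orsay, 1984--85.
\bibitem{GXY} Y.~Gao, L.~Xu and L.~Yang, Non-recurrent rational maps with disconnected Julia set, arXiv:2509.06645.
\bibitem{KS} O.~Kozlovski and S.~van Strien, Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials, \emph{Proc. London Math. Soc.} 99 (2009), 275--296.
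\bibitem{Mc} C.~McMullen, Automorphisms of rational maps, in \emph{Holomorphic Functions and Moduli I}, Springer, 1988, 31--60.
\bibitem{Mi} J.~Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton University Press, 2006.
\bibitem{MiL} J.~Milnor, Local connectivity of Julia sets: expository lectures, in \emph{The Mandelbrot Set, Theme and Variations}, Cambridge University Press, 2000, 67--116.
\bibitem{MiP} J.~Milnor, Periodic orbits, external rays and the Mandelbrot set: an expository account, \emph{Ast\'erisque} 261 (2000), 277--333.
\bibitem{PT} K.~Pilgrim and L.~Tan, Rational maps with disconnected Julia set, \emph{Ast\'erisque} 261 (2000), 349--384.
\bibitem{Po} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.
\bibitem{QY} W.~Qiu and Y.~Yin, Proof of the Branner--Hubbard conjecture on Cantor Julia sets, \emph{Sci. China Ser. A} 52 (2009), 45--65.
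\bibitem{Sh} M.~Shishikura, On the quasiconformal surgery of rational functions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 20 (1987), 1--29.
\bibitem{So} D.~E.~K. S\o rensen, Infinitely renormalizable quadratic polynomials, with non-locally connected Julia set, \emph{J. Geom. Anal.} 10 (2000), 169--206.
\bibitem{Su} D.~Sullivan, Quasiconformal homeomorphisms and dynamics I, \emph{Ann. of Math.} 122 (1985), 401--418.
\bibitem{Ze} J.~Zeng, Wandering exposed Julia components of rational maps, arXiv:2610.31055.
\end{thebibliography}
\end{document}
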